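\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ret}{\mathrm{ret}}
\newcommand{\adv}{\mathrm{adv}}
\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\title{\bf Sharp Time-Ordered Functions for Wightman Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every Wightman theory has \emph{sharp} time-ordered functions. For any number of points we construct tempered distributions which serve as the vacuum expectation values of arbitrary products of time-ordered products. They extend the Wightman functions, factorize causally, are Poincar\'e covariant, and respect the mass spectrum of the theory below any prescribed mass. No mass gap, energy bound or operator product expansion is assumed. The proof contracts each group of points to a pole, a step resembling the cone construction of Ciolli, Ruzzi and Vasselli, and repairs the resulting loss of locality by an integral over closed time paths. The time-ordered products themselves are obtained as operators on an extension of the state space with indefinite metric.
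\end{abstract}

\tableofcontents

\section{Introduction}
The axioms of quantum field theory are stated in terms of Wightman functions \cite{SW}, whereas scattering theory, dispersion relations and perturbation theory are written in terms of time-ordered and retarded functions. Formally, one passes from the former to the latter by multiplying with step functions of the time differences. Since Wightman functions are distributions, this product has no meaning where two or more points coincide.

Two ways around this difficulty are in use. One may smooth the step functions, as in Hepp's derivation of the reduction formulas \cite{He}, at the price of Lorentz covariance and of exact causal supports. Or one may postulate that sharp functions exist, and develop the consequences in the formalism of Epstein, Glaser and Stora \cite{EGS,Ep}. Eckmann and Epstein related this postulate to the extension of the Schwinger functions to coinciding points \cite{EE}. For Wick polynomials of free fields it is a theorem of Epstein and Glaser \cite{EG}, whose proof rests on the Wick expansion.\smallskip

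The question is whether the postulate follows from the Wightman axioms.\smallskip

It goes back at least to Steinmann \cite{St}. We know of positive answers only for functions of few points, associated with the work of Steinmann and of Stora. The general case is recorded as unsolved by Kravchuk, Qiao and Rychkov \cite[Conclusions]{KQR}, who refer to \cite[p.~505]{BLOT}.

To extend one distribution to the coinciding points is easy. What the applications require is the whole collection
\begin{equation}\label{intro}
\langle\Omega,\,T(X_1)\cdots T(X_k)\,\Omega\rangle\ ,
\end{equation}
where $X_1,\dots,X_k$ are groups of points. The momentum flowing between consecutive groups must lie in the physical spectrum, and $T(X'\cup X'')=T(X')T(X'')$ must hold when no point of $X'$ is in the past of a point of $X''$. In particular, spacelike separated groups must commute. The usual Taylor subtraction does not ensure this, since the subtracted term is spread over the support of a cutoff function, and a general theory offers no known pointlike field to put in its place.

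The present paper constructs the distributions \eqref{intro} for every Wightman theory and any number of points (Theorem \ref{main}). The construction is linear: it uses only temperedness, locality and the spectrum condition of the given $n$-point functions (Theorem \ref{linear}).\smallskip

The proof has a parallel in the work of Ciolli, Ruzzi and Vasselli on the electromagnetic field \cite{CRV}. They obtain a potential by fixing a \emph{pole} and contracting space-time to it. This potential is neither local nor covariant. Causality is recovered from loops with a fixed base point, and a change of the paths leading to that point acts by conjugation. Here we fix a pole in each group $X_a$ and contract the group to it, Section \ref{cone}. This gives an extension which is again neither local nor covariant. The r\^ole of the loops is played by closed time paths through the poles, based in the remote past or in the remote future, Section \ref{paths}. These two choices are conjugate, and the paths through spacelike separated poles commute. We attach the remaining points to their poles by massive lines and integrate over them, Section \ref{integration}. The integral fails to be local in the same way as the extension does, up to an invertible factor, and so it supplies the missing counterterm.

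The tools come from causal perturbation theory. The closed time paths are Bogoliubov's interacting fields \cite{BS}, the integration is modelled on the adiabatic limit of \cite{EG}, and the use of partitions of unity follows \cite{PS,BF}. Lorentz covariance is restored in Section \ref{wightman} by the finite covariance theorem of Bros, Epstein and Glaser \cite{BEG}.

\section{Preliminaries}
In this section we state the problem, introduce an algebra which keeps track of causal factorization, and describe the massive functions to be used as weights.

\subsection{Local families and time-ordered systems}

\paragraph{Notation.} The metric of $\bR^4$ has signature $(+,-,-,-)$. We write $V$ for the open forward cone, $V_\mu:=\{p\in\bar V: p^2\ge\mu^2\}$ and $e:=(1,0,0,0)$. The Euclidean norm is $|\cdot|$, and $\langle z\rangle:=(1+|z|^2)^{1/2}$.

Let $I$ be a finite set. The \emph{spectrum} of $t\in\cS'(\bR^{4I})$ is the support of $\hat t$, where $t(x)=\int\hat t(p)\,e^{-i\sum p_i\cdot x_i}dp$. We put $p_Y:=\sum_{i\in Y}p_i$. We say that $t$ has \emph{order at most $N$} if it is bounded by a polynomially weighted supremum of the derivatives of the test function up to order $N$. Such a $t$ can be multiplied by $C^N$ functions with polynomially bounded derivatives. The product is continuous under \emph{convergence in $C^N$}, by which we mean locally uniform convergence of the derivatives up to order $N$ under a common polynomial bound.

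For disjoint $X',X''\subset I$ we write $X'\gtrsim X''$ at $x\in\bR^{4I}$ if $x_i\notin x_j-\bar V$ for all $i\in X'$, $j\in X''$. We write $X'\perp X''$ if also $X''\gtrsim X'$. Both conditions are open.

\paragraph{Words.} A \emph{word} $\omega=(X_1|\cdots|X_k)$ is an ordered partition of $I$ into non-empty \emph{blocks}, and $[\omega]$ is the underlying partition. The \emph{cuts} of $\omega$ are the sets $X_1\cup\dots\cup X_l$ with $0<l<k$. We fix $\mu>0$ and closed sets
\begin{equation}\label{Sigma}
V_\mu\ \subseteq\ \Sigma_Y\ \subseteq\ \bar V\ ,\qquad \emptyset\ne Y\subsetneq I\ .
\end{equation}
A tempered distribution is \emph{of type $\omega$} if it is translation invariant and $p_Y\in\Sigma_Y$ on its spectrum for every cut $Y$ of $\omega$. If $\omega'$ arises from $\omega$ by splitting blocks, type $\omega'$ implies type $\omega$. The type is preserved under multiplication by translation invariant polynomials. It is also preserved by smooth functions of the differences inside the blocks which have polynomially bounded derivatives.

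\begin{definition}\label{system}
Let $\fP$ be a set of partitions of $I$, closed under refinement. A \textbf{system on $\fP$} assigns to each word with $[\omega]\in\fP$ a distribution $t_\omega$ of type $\omega$, in such a way that:
\begin{itemize}
\item[(F)] if $\omega'$ arises from $\omega$ by splitting a block into $X'|X''$, then $t_\omega=t_{\omega'}$ where $X'\gtrsim X''$;
\item[(L)] if $\omega'$ arises from $\omega$ by exchanging adjacent blocks $X',X''$, then $t_\omega=t_{\omega'}$ where $X'\perp X''$.
\end{itemize}
It is a \textbf{local family} if $\fP$ contains only the partition into singletons, and a \textbf{complete system} if $\fP$ contains all partitions.
\end{definition}

The permuted Wightman functions of $n$ fields form a local family. The problem is to extend it to a complete system, whose members are then the distributions \eqref{intro}.

\subsection{The algebra of words}
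Let $\fA$ be the algebra with basis the products $T(X_1)\cdots T(X_k)$ of pairwise disjoint non-empty subsets of $I$. Products of overlapping subsets are zero, and $T(\emptyset):=1$. It is graded by the subsets of $I$, and its component of degree $I$ has the words as a basis. A map defined on words is extended to $\fA$ by linearity, and by zero on the other components.

For $x\in\bR^{4I}$, let $\cJ_x$ be the graded ideal generated by the elements $T(X'\cup X'')-T(X')T(X'')$ with $X'\gtrsim X''$ at $x$. We write $\equiv$ for congruence modulo $\cJ_x$. The elements $S(Y):=\sum_{X\subseteq Y}T(X)$ are invertible, and
\begin{equation}\label{fact}
S(Y'\cup Y'')\ \equiv\ S(Y')\,S(Y'')\qquad\text{if } Y'\gtrsim Y''\text{ at }x\ .
\end{equation}

\paragraph{Germs.} Let $t$ be a system on $\fP$. Denote by $[x]$ the partition of $I$ into classes of coinciding points. An \emph{$x$-resolution} of $\omega$ is obtained by splitting each block into its classes of coinciding points, listed so that each class is $\gtrsim$ the following ones of the same block. Listing by decreasing time gives one. Its partition is the common refinement $[\omega]\wedge[x]$. If this belongs to $\fP$, let $\gamma_x(\omega)$ be the germ at $x$ of $t_{\omega'}$, with $\omega'$ an $x$-resolution of $\omega$. Otherwise put $\gamma_x(\omega):=0$.

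\begin{lemma}\label{germs}
The map $\gamma_x$ is well defined and annihilates $\cJ_x$. The germs $\gamma_x(\omega)$ define a distribution on the open set $\{x:[\omega]\wedge[x]\in\fP\}$, which equals $t_\omega$ if $[\omega]\in\fP$.
\end{lemma}
\begin{proof}
Two linear extensions of a partial order are connected by exchanges of adjacent incomparable elements. So two $x$-resolutions are connected by exchanges of adjacent spacelike separated classes, and (L) shows that $\gamma_x$ is well defined. If $\omega'$ arises from $\omega$ by a splitting with $X'\gtrsim X''$ at $x$, an $x$-resolution of $\omega'$ is also one of $\omega$. Hence $\gamma_x$ annihilates $\cJ_x$.

If $[\omega]\in\fP$, then $\gamma_x(\omega)$ is the germ of $t_\omega$, by repeated use of (F). Finally, let $\omega'$ be an $x$-resolution of $\omega$ with $[\omega']\in\fP$. For $x'$ near $x$, any $x'$-resolution of $\omega'$ is an $x'$-resolution of $\omega$. So $\gamma_{x'}(\omega)$ is the germ of $t_{\omega'}$ at $x'$.
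\end{proof}

We denote these distributions again by $t_\omega$. They satisfy (F) and (L) wherever they are defined.

\paragraph{Closed time paths.} For $Z\subset I$ and $o\in I\setminus Z$ define
\begin{equation}\label{RA}
R_o:=S(Z)^{-1}S(Z\cup o)-1\ ,\qquad A_o:=S(Z\cup o)S(Z)^{-1}-1=S(Z)\,R_o\,S(Z)^{-1}\ .
\end{equation}
The following properties are standard \cite{BS,EG}.

\begin{lemma}\label{bog}
(i) Modulo $\cJ_x$, the element $R_o$ involves only $o$ and those $i\in Z$ with $x_i\in x_o-\bar V$. The same holds for $A_o$ with $x_o+\bar V$.\\
(ii) If $o,o'\notin Z$ and $o\perp o'$ at $x$, then $R_oR_{o'}\equiv R_{o'}R_o$.
\end{lemma}
\begin{proof}
(i) Let $Z''$ consist of the $i\in Z$ with $x_i\in x_o-\bar V$, and let $Z':=Z\setminus Z''$. Then $Z'\gtrsim Z''\cup o$, so $1+R_o\equiv S(Z'')^{-1}S(Z''\cup o)$ by \eqref{fact}. The proof for $A_o$ is symmetric.

(ii) Define $Z',Z''$ as above, with $o'$ in place of $o$. Then $Z'\cup o\gtrsim Z''\cup o'$, and
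\[
S(Z\cup o)\,S(Z)^{-1}S(Z\cup o')\ \equiv\ S(Z'\cup o)\,S(Z''\cup o')\ \equiv\ S(Z\cup o\cup o')\ .
\]
Thus $(1+R_o)(1+R_{o'})\equiv S(Z)^{-1}S(Z\cup o\cup o')$, which is symmetric in $o,o'$.
\end{proof}

\subsection{Massive weights}\label{weights}
We use the following facts on Laplace transforms \cite{SW,Vl}. The tempered distributions with spectrum in a closed convex cone containing no line are the boundary values of the functions holomorphic in the associated tube which grow at most like a power, at infinity and at the boundary. They form an associative algebra, whose product is separately continuous.

Fix $N$ and put $\nu:=N+2$. For $\zeta=\xi-i\eta$ with $\eta\in V$, let $r(\zeta):=\sqrt{-\zeta^2}$ be the principal root. A computation in the rest frame of $\eta$ gives $\mathrm{Re}\,r(\zeta)\ge\sqrt{\eta^2}$. Define
\[
E(\zeta):=\big(1-e^{-\mu r(\zeta)}\big)^{2\nu}\ ,\qquad \phi(\zeta):=1-E(\zeta)\ .
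\]
The boundary values $E^+,\phi^+$ are obtained by putting $r=\sqrt{-\xi^2}$ for $\xi^2\le0$ and $r=\pm i\sqrt{\xi^2}$ on $\pm\bar V$. Putting instead $r=i\sqrt{\xi^2}$ on both cones gives even functions $E^T,\phi^T$, which agree with $E^+,\phi^+$ outside $-\bar V$. For a word $\omega$ and $i\neq j$ set
\[
\phi^{ij}_\omega=\phi^{ji}_\omega:=\begin{cases}\phi^+(x_i-x_j)&\text{if the block of $i$ precedes that of $j$,}\\ \phi^T(x_i-x_j)&\text{if $i,j$ lie in the same block,}\end{cases}
\qquad E^{ij}_\omega:=1-\phi^{ij}_\omega\ .
\]
These functions satisfy the identities in (F) and (L).

\begin{lemma}\label{mult}
(i) $E^+$ and $E^T$ are of class $C^{N+1}$, with polynomially bounded derivatives. For $l\le N+1$, their derivatives of order $l$ are $O(|\xi|^{2\nu-l})$ at the origin.\\
(ii) If $t$ is of type $\omega$ and of order at most $N$, then so are $\phi_\omega^{ij}t$ and $E_\omega^{ij}t$. On the spectrum of $\phi^{ij}_\omega t$ we have $p_Y\in V_\mu$ for every cut $Y$ separating $i$ from $j$.\\
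(iii) Let the block of $i$ precede that of $j$. For any $t$ of type $\omega$, the limit of $t/E(x_i-x_j-i\eps e)$ as $\eps\downarrow0$ exists and is of type $\omega$. If $t=E^{ij}_\omega t'$, with $t'$ as in (ii), the limit is $t'$.
\end{lemma}
\begin{proof}
(i) $E$ is $r^{2\nu}$ times an entire function of $r$. Off the light cone, a derivative of order $l$ is therefore a sum of terms of the form
\[
(\text{monomial of degree }2j-l\text{ in }\xi)\cdot r^{2\nu-2j}\cdot(\text{entire function of }r)\ ,\qquad j\le l\ .
\]
For $l<\nu$ these vanish on the light cone, and they are polynomially bounded for $\mathrm{Re}\,r\ge0$. The estimate at the origin follows from $|r|\le|\xi|$. The same expressions show that $E(\xi-i\eps e)\to E^+(\xi)$ in $C^N$.

(ii) We have $|\phi(\zeta)|\le Ce^{-\mu\sqrt{\eta^2}}$. So the spectrum of $\phi^+$ lies in the half-space $p\cdot\eta\ge\mu\sqrt{\eta^2}$ for every $\eta\in V$, that is, in $V_\mu$. Multiplication by $\phi(x_i-x_j-i\eps e)$ thus adds a vector of $V_\mu$ to $p_Y$ for the cuts separating $i$ from $j$, and does not affect the other cuts. Now use $\bar V+V_\mu\subseteq V_\mu\subseteq\Sigma_Y$ and let $\eps\downarrow0$. If $i,j$ lie in the same block, approximate $\phi^T$ in $C^N$ by mollification.

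(iii) We have $|1/E(\zeta)-1|\le C\big(1+(\eta^2)^{-\nu}\big)e^{-\mu\sqrt{\eta^2}}$. So $1/E$ has a tempered boundary value, with spectrum in $\{0\}\cup V_\mu$. Choose one point in each block, including $i$ and $j$, and regard the differences inside the blocks as distributional parameters. In the consecutive differences of the chosen points, $t$, $E^+$ and $1/E$ all have spectrum in a product of cones $\bar V$. The claims follow from the properties of this algebra, and the type is preserved as in (ii).
\end{proof}

\section{Poles, closed paths and the extension to a diagonal}
In this section we carry out one step of the induction over partitions. We fix a partition $\cP=\{X_1,\dots,X_k\}$, not into singletons, and a system $t$ on the set $\fP$ of all strictly finer partitions. The letters $\pi,\pi'$ denote words with partition $\cP$.

We choose a \emph{pole} $o_a$ in each block $X_a$ and put $y_a:=x_{o_a}$. The other indices are the \emph{satellites} and form a set $Z$. For a satellite $i\in X_a$ we write $o(i):=o_a$ and $\xi_i:=x_i-y_a$. By Lemma \ref{germs}, each $t_\pi$ is already defined outside the diagonal $\Delta:=\{\xi=0\}$. We have to extend it across $\Delta$, so that it is of type $\pi$ and (L) holds.

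\subsection{The cone extension}\label{cone}
A \emph{provisional extension} is a family $u=(u_\pi)$ such that $u_\pi$ is of type $\pi$ and equals $t_\pi$ outside $\Delta$.

\begin{lemma}\label{prov}
Provisional extensions exist.
\end{lemma}
\begin{proof}
Consider all splittings $s$ of one block of $\cP$ into $X'|X''$. The open cones $\{X'\gtrsim X''\}$ depend only on $\xi$ and cover $\{\xi\ne0\}$. Take a subordinate smooth partition of unity $\chi_s(\xi)$, homogeneous of degree $0$. Outside $\Delta$ we have $t_\pi=\sum_s\chi_st_{\pi_s}$, where $\pi_s$ is the split word.

Let $N$ bound the orders of the $t_{\pi_s}$, and let $h\in C_c^\infty(\bR^{4Z})$ equal $1$ near $0$. For a test function $f$ put
\[
f^c(\xi,y):=f(\xi,y)-h(\xi)\sum_{|\alpha|\le N}\frac{\xi^\alpha}{\alpha!}\,\partial_\xi^\alpha f(0,y)\ .
\]
Near $\Delta$ this is an integral along the contraction of each block to its pole,
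\[
f^c(\xi,y)=\frac1{N!}\int_0^1(1-\lambda)^N\,\partial_\lambda^{N+1}f(\lambda\xi,y)\,d\lambda\ .
\]
Hence $\chi_sf^c$ is a rapidly decreasing $C^N$ function which depends continuously on $f$, and $u_\pi(f):=\sum_st_{\pi_s}(\chi_sf^c)$ is a tempered extension of $t_\pi$. The map $f\mapsto\chi_sf^c$ acts on $\xi$ alone, whereas the type $\pi$ concerns only the momenta conjugate to $y$ at fixed $\xi$. So $u_\pi$ is of type $\pi$.
\end{proof}

\paragraph{The defect.} Let $\pi,\pi'$ differ by the exchange of adjacent blocks $X_a,X_b$. The \emph{defect} $D_{\pi\pi'}$ is the restriction of $u_\pi-u_{\pi'}$ to the open set $\{X_a\perp X_b\}$. By Lemma \ref{germs} it is supported in $\Delta$. If $k=1$ there is no defect, so we suppose $k\ge2$.

In the next two subsections we assume that all defects are annihilated by the coordinates of $\xi$. This means that
\begin{equation}\label{simple}
D_{\pi\pi'}=\delta(\xi)\,\beta_{\pi\pi'}(y)\ ,
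\end{equation}
where $\beta_{\pi\pi'}$ is a distribution on $O_{ab}:=\{y:(y_a-y_b)^2<0\}$. The general case will be reduced to this one.

\subsection{Weighted closed paths}\label{paths}
Let $N$ bound the orders of all $u_\pi$ and of all $t_\omega$ with $[\omega]\in\fP$, and take the weights of Subsection \ref{weights} for this $N$. Call $\{i,j\}$ a \emph{cross pair} if $i$ and $j$ lie in different blocks of $\cP$. For every word define
\begin{equation}\label{m}
m_\omega:=\prod_{i\in Z}\phi_\omega^{i\,o(i)}\prod_{\text{cross pairs}}E^{ij}_\omega\ .
\end{equation}
The first product ties each satellite to its pole by a massive line. The second suppresses the collisions for which time-ordering is not yet available. Since $\phi^T(0)=1$,
\begin{equation}\label{q}
m_\pi|_\Delta=q_\pi(y):=\prod_{a<b}\big(E_\pi^{o_ao_b}\big)^{|X_a||X_b|}\ .
\end{equation}

Let $\Xi$ be the open set where no cross pair coincides. Call a word \emph{admissible} if no two poles lie in the same block. An admissible word either has partition $\cP$, or satisfies $[\omega]\wedge[x]\in\fP$ for all $x\in\Xi$. In the second case Lemma \ref{germs} defines $t_\omega$ on $\Xi$. In the first case we put $t_\omega:=u_\omega$ for the present subsection. Finally, let
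\[
\theta_\eps:=\prod_{\text{cross pairs}}\theta\big(|x_i-x_j|/\eps\big)\ ,
\]
where $\theta$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$.

\begin{lemma}\label{M}
For admissible $\omega$, the limit $M(\omega):=\lim_{\eps\downarrow0}\theta_\eps m_\omega t_\omega$ exists in $\cS'(\bR^{4I})$ and is of type $\omega$. On its spectrum, $p_Y\in V_\mu$ for every cut $Y$ which separates a satellite from its pole.
\end{lemma}
\begin{proof}
Suppose that a block $Y$ of $\omega$ contains a cross pair. On $\Xi$ the points of $Y$ do not all coincide. So we can split $Y$ by (F), using a partition of unity which depends only on the differences inside $Y$ and is homogeneous of degree $0$. Iterating, we obtain a finite sum
\[
t_\omega=\sum_{\omega'}\chi_{\omega'}\,t_{\omega'}\qquad\text{on }\Xi\ .
\]
Here $\omega'$ arises from $\omega$ by splitting, and its blocks contain no cross pair. Thus $t_{\omega'}$ is defined everywhere, is of type $\omega$ and has order at most $N$. If no splitting is needed, the sum has the single term $t_\omega$.

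Let $d(x)$ be the least distance within a cross pair. Where $d\le1$, the derivatives of order $l\le N$ of $\chi_{\omega'}$ are $O(d^{-l})$. By Lemma \ref{mult}(i), those of $m_\omega$ are $O(d^{2\nu-l})$, up to a polynomial factor. Since $2\nu>N$, the function $m_\omega\chi_{\omega'}$ extends by zero to a $C^N$ function, and $\theta_\eps m_\omega\chi_{\omega'}$ converges to it in $C^N$. This proves that the limit exists.

The same convergence holds for $\theta'_\eps$, the part of $\theta_\eps$ made of the cross pairs inside the blocks of $\omega$. Now $\theta'_\eps\chi_{\omega'}$ is a smooth function of the differences inside these blocks, with bounded derivatives. So $\theta'_\eps\chi_{\omega'}t_{\omega'}$ is of type $\omega$. Multiply by the factors of $m_\omega$, apply Lemma \ref{mult}(ii), and let $\eps\downarrow0$.
\end{proof}

For $\pi=(X_{a_1}|\cdots|X_{a_k})$ we use the elements \eqref{RA}, with $Z$ the set of satellites, and define
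\[
\rho^{\ret}_\pi:=M\big(R_{o_{a_1}}\cdots R_{o_{a_k}}\big)\ ,\qquad
\rho^{\adv}_\pi:=M\big(A_{o_{a_1}}\cdots A_{o_{a_k}}\big)\ .
\]
Every word in these products is admissible and contains the poles in the order given by $\pi$.

\begin{proposition}\label{rho}
(i) On the support of $\rho_\pi^\ret$, every satellite lies in the closed past cone of some pole. The same holds for $\rho_\pi^\adv$ with the future cones.\\
(ii) On the spectrum of $\rho^\ret_\pi-\rho^\adv_\pi$ we have $\sum_{i\in Z}|p_i^0|\ge\mu$.\\
(iii) If $\pi,\pi'$ differ by the exchange of adjacent blocks $X_a,X_b$, then
\[
\rho_\pi^\ret-\rho_{\pi'}^\ret=\delta(\xi)\,q_\pi(y)\,\beta_{\pi\pi'}(y)\qquad\text{on }\{y\in O_{ab}\}\ .
\]
\end{proposition}
\begin{proof}
Since the weights satisfy (F), the map $\omega\mapsto m_\omega\gamma_x(\omega)$ annihilates $\cJ_x$. For $x\in\Xi\setminus\Delta$, it gives the germ of $M(\omega)$ for every admissible word. For $x\in\Xi\cap\Delta$ it does so as well, except on the words with partition $\cP$, where it gives zero.

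(i) Let $x\in\Xi$ have a satellite outside all the past cones. Then $x\notin\Delta$, and by Lemma \ref{bog}(i) the component of degree $I$ of $\prod R_{o_a}$ lies in $\cJ_x$. So $\rho_\pi^\ret$ vanishes near $x$. The claim on all of $\bR^{4I}$ follows from $\rho_\pi^\ret=\lim\theta_\eps\rho_\pi^\ret$. The advanced case is the same.

(ii) Write $S=S(Z)$ and $B=\prod R_{o_a}$. By \eqref{RA},
\[
\textstyle\prod A_{o_a}-B=(S-1)BS^{-1}+B(S^{-1}-1)\ .
\]
Each word on the right begins or ends with a block $Y\subseteq Z$. The adjoining cut separates satellites from their poles, so $\pm p_Y\in V_\mu$ by Lemma \ref{M}.

(iii) Let $x\in\Xi$ with $y\in O_{ab}$. By Lemma \ref{bog}(ii), the products defining $\rho_\pi^\ret$ and $\rho_{\pi'}^\ret$ are congruent modulo $\cJ_x$. Hence the difference vanishes near $x$ if $x\notin\Delta$. If $x\in\Delta$, only the words with partition $\cP$ contribute to it. The only such word in the first product is $\pi$, with coefficient $1$, and in the second it is $\pi'$. Near $x$ we have $X_a\perp X_b$ and $m_\pi=m_{\pi'}$. So the difference is $m_\pi D_{\pi\pi'}=\delta(\xi)q_\pi\beta_{\pi\pi'}$, by \eqref{simple} and \eqref{q}.

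This proves the formula on $\Xi$. Multiply it by $\theta_\eps$ and let $\eps\downarrow0$. The right side converges to $m_\pi D_{\pi\pi'}$ on all of $\{y\in O_{ab}\}$, because $\theta_\eps m_\pi\to m_\pi$ in $C^N$ and $D_{\pi\pi'}$ has order at most $N$.
\end{proof}

\subsection{Integration over the satellites}\label{integration}
We now use the coordinates $(z,y)$, with $z=(x_i)_{i\in Z}$. Choose $g\in\cS(\bR^{4Z})$ with $g(0)=1$ and compact spectrum, and put $g_\eps(z):=g(\eps z)$.

\begin{proposition}\label{K}
The limit $K_\pi(f):=\lim_{\eps\downarrow0}\rho^\ret_\pi(g_\eps\otimes f)$ defines a tempered distribution in $y$. The distribution $\delta(\xi)K_\pi(y)$ is of type $\pi$, and
\begin{equation}\label{Kdef}
K_\pi-K_{\pi'}=q_\pi\,\beta_{\pi\pi'}\qquad\text{on }O_{ab}\ .
\end{equation}
\end{proposition}
\begin{proof}
Let $\mathcal B$ be the Fr\'echet space of the smooth functions $b(z)$ for which all the seminorms $\sup\langle z\rangle^{|\alpha|-1}|\partial^\alpha b|$ are finite. Then $g_\eps\to1$ in $\mathcal B$, and the same holds for any fixed translate of $g_\eps$. We claim that, for Schwartz functions $b$ and $f$,
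\begin{equation}\label{bound}
|\rho_\pi^\ret(b\otimes f)|\ \le\ \|b\|_{\mathcal B}\,\|f\|_{\cS}\ ,
\end{equation}
with suitable continuous seminorms. This gives the existence of $K_\pi$ and its temperedness. It also gives translation invariance, since a translation of $f$ can be traded for one of $g_\eps$.

To prove the claim, put $\tau:=\sum_{i\in Z}z_i^0$ and $\kappa(z):=\kappa_0(\tau/\langle z\rangle)$. Here $\kappa_0$ is smooth, vanishes on $(-\infty,-\frac12]$ and equals $1$ on $[\frac12,\infty)$. Multiplication by $\kappa$ is continuous on $\mathcal B$. Write
\[
\rho_\pi^\ret=\kappa\,\rho_\pi^\ret+(1-\kappa)\,\rho_\pi^\adv+(1-\kappa)\,(\rho_\pi^\ret-\rho_\pi^\adv)\ .
\]
By Proposition \ref{rho}(i), $\tau\le-|z|/\sqrt2+C|y|$ on the support of $\rho_\pi^\ret$, and $\tau\ge|z|/\sqrt2-C|y|$ on that of $\rho_\pi^\adv$. So the first two terms are supported where $|z|\le C'\langle y\rangle$, and they obey \eqref{bound}.

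For the third term, let $\psi$ be a smooth function of the satellite momenta which vanishes near $0$ and equals $1$ outside a small ball. By Proposition \ref{rho}(ii), the value of $\rho_\pi^\ret-\rho_\pi^\adv$ does not change when $(1-\kappa)b$ is replaced by $\psi(D)[(1-\kappa)b]$. The operator $\psi(D)$ maps $\mathcal B$ continuously into $\cS$. Indeed, it is the $l$-th power of the Euclidean Laplacian followed by convolution with the transform of $\pm\psi(p)|p|^{-2l}$. The former gains $2l$ powers of decay, and the latter is a rapidly decreasing kernel for large $l$. This proves \eqref{bound}.

Next we determine the spectrum. Fix $l<k$ and put $Y_l:=X_{a_1}\cup\dots\cup X_{a_l}$. In any word $\omega$ occurring in $\rho_\pi^\ret$, let $Y$ be the cut just after the block of the $l$-th pole. Either $Y=Y_l$, or $Y$ separates a satellite from its pole. In both cases $p_Y\in\Sigma_{Y_l}$ on the spectrum of $M(\omega)$, by Lemma \ref{M} and \eqref{Sigma}. Testing with $g_\eps$ confines the satellite momenta to a ball of radius $O(\eps)$. So the sum of the momenta of the first $l$ poles lies within $O(\eps)$ of the closed set $\Sigma_{Y_l}$, and in the limit it lies in this set. Hence $\delta(\xi)K_\pi$ is of type $\pi$.

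Finally, \eqref{Kdef} follows from Proposition \ref{rho}(iii), because $g_\eps\to1$ locally with all derivatives.
\end{proof}

\subsection{The restoration of locality}

\begin{proposition}\label{repair}
If the defects of $u$ have the form \eqref{simple}, there are distributions $C_\pi(y)$ such that $u_\pi-\delta(\xi)C_\pi(y)$ is a provisional extension satisfying (L).
\end{proposition}
\begin{proof}
The distribution $v_\pi:=q_\pi u_\pi-\delta(\xi)K_\pi$ is of type $\pi$. Where $X_a\perp X_b$ we have $q_\pi=q_{\pi'}$, so \eqref{simple} and \eqref{Kdef} give $v_\pi=v_{\pi'}$. Thus $v$ satisfies (L).

We divide $v_\pi$ by the factors $E_\pi^{o_co_d}$ of $q_\pi$, one at a time, using Lemma \ref{mult}(iii). Each division preserves the type. It also preserves the equality of the members $\pi$ and $\pi'$ on $\{X_a\perp X_b\}$. For if $\{c,d\}\ne\{a,b\}$, the smooth approximating multipliers are the same for $\pi$ and $\pi'$. If $\{c,d\}=\{a,b\}$, they converge in $C^\infty(O_{ab})$ to the same function. The outcome is $u_\pi-\delta(\xi)C_\pi$, where $C_\pi=q_\pi^{-1}K_\pi$.
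\end{proof}

\begin{theorem}[Time-ordering of local families]\label{linear}
Let a system be given on a set of partitions which contains all strict refinements of $\cP$, but not $\cP$ itself. Then it can be extended to $\cP$. Two such extensions differ by a finite sum
\begin{equation}\label{contact}
\sum_\alpha\partial^\alpha\delta(\xi)\,C_{\alpha,\pi}(y)\ ,
\end{equation}
where each $C_\alpha$ is a local family in $k$ points. In particular, every local family extends to a complete system with the same sets $\Sigma_Y$.
\end{theorem}
\begin{proof}
Take a provisional extension $u$. Its defects have finite order and are supported in $\Delta$. So there is $l\ge0$ such that they are annihilated by all monomials in $\xi$ of degree $l+1$.

For $|\alpha|=l$, the distributions $\xi^\alpha t_\omega$ form a system on $\fP$, and $\xi^\alpha u$ is a provisional extension of it with defects of the form \eqref{simple}. Let $C^\alpha$ be given by Proposition \ref{repair}, and put
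\[
u'_\pi:=u_\pi-\sum_{|\alpha|=l}\frac{(-1)^l}{\alpha!}\,\partial^\alpha\delta(\xi)\,C^\alpha_\pi(y)\ .
\]
This is a provisional extension of $t$. For $|\alpha|=l$, the family $\xi^\alpha u'=\xi^\alpha u-\delta(\xi)C^\alpha$ satisfies (L). So the defects of $u'$ are annihilated by all monomials of degree $l$. After $l+1$ such steps there is no defect left. Condition (F) concerns only points outside $\Delta$, where it holds by Lemma \ref{germs}. This gives the extension.

By (F), the difference of two extensions is supported in $\Delta$, hence of the form \eqref{contact}. Its coefficients inherit translation invariance, the spectrum condition and (L). The last statement follows by adding the partitions one at a time, finer ones first.
\end{proof}

\begin{remark}
Two features of the proof deserve mention.
\begin{enumerate}
\item The counterterm $C_\pi$ depends on all the poles, and is not presented as a correlation function of a composite field. This is why no operator product expansion is needed.
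\item All the weights have spectrum in $\{0\}\cup V_\mu$, with $\mu$ arbitrary. For this reason mass gaps and isolated mass shells below $\mu$ survive the construction.
\end{enumerate}
\end{remark}

\section{Time-ordered functions of a Wightman theory}\label{wightman}
We now show that the extension can be chosen covariant, and apply it to Wightman fields. In this section the sets $\Sigma_Y$ are Lorentz invariant. The Lorentz algebra $\fg$ then acts on the space of systems on any $\fP$. A vector is called \emph{finite} if it lies in a finite-dimensional $\fg$-submodule.

\subsection{Lorentz covariance}
The next lemma is a form of the theorem of Bros, Epstein and Glaser \cite{BEG}, conjectured by Streater. We include a proof of the version we need.

\begin{lemma}\label{BEG}
Every local family is finite.
\end{lemma}
\begin{proof}
For one point the family is a constant, so let $n=|I|\ge2$. Fix an ordering of $I$ and use the consecutive differences $\zeta$ as variables. The members of the family for this ordering and for its reverse are boundary values of functions holomorphic in opposite tubes. These are bounded by $C\langle\zeta\rangle^N(1+\mathrm{dist}^{-N})$, where dist is the distance to the boundary of the tube.

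Let $W:=\{\xi:\xi^1>|\xi^0|\}$. On $W^{n-1}$ and on $(-W)^{n-1}$ all points are mutually spacelike, so the two boundary values agree. By the edge-of-the-wedge theorem \cite{SW}, the two functions continue each other there. Call the resulting function $w$.

Let $\Lambda(s)$ be the boosts of $W$, with generator $B$, and let $\zeta\in W^{n-1}$. The point $\Lambda(s)\zeta$ lies in one of the tubes when $\sin\mathrm{Im}\,s\ne0$, and in $(\pm W)^{n-1}$ otherwise. So $f(s):=w(\Lambda(s)\zeta)$ is entire and $2\pi i$-periodic, and
\[
|f(s)|\le C_\zeta\,e^{2N|\mathrm{Re}\,s|}\,|\sin\mathrm{Im}\,s|^{-N}\ .
\]
The last factor can be dropped, by the mean value inequality for $\log|f|$ on unit discs. Hence $f$ is a Laurent polynomial in $e^s$ of degree at most $2N$. With $Q(\lambda):=\prod_{|j|\le2N}(\lambda-j)$, we obtain $Q(B)w=0$ on $W^{n-1}$, and then everywhere by analyticity.

One value of $N$ serves for all orderings and for all Lorentz transforms of the family. So $Q(B')$ annihilates the closed span of its orbit, for every conjugate $B'$ of $B$. The conjugates of $B$ span $\fg$. By the Poincar\'e--Birkhoff--Witt theorem, the module generated by the family is finite-dimensional.
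\end{proof}

\begin{proposition}\label{cov}
Let $F$ be a finite-dimensional $\fg$-module. Every invariant local family with values in $F$ extends to an invariant complete system with values in $F$.
\end{proposition}
\begin{proof}
We first show, by induction over the partitions, that every system is finite. The start is Lemma \ref{BEG}. When a partition $\cP$ is added, the restriction map is equivariant, and its kernel consists of terms \eqref{contact}, which are finite by the same lemma.

Given a system on the larger set, lift a basis of the finite-dimensional module generated by its restriction. Up to linear combinations of the lifts, the action of a basis of $\fg$ on them produces finitely many elements of the kernel. These generate a finite-dimensional module. Together with the lifts, it spans a finite-dimensional module. The given system differs from a vector of this module by an element of the kernel, so it is finite.

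Now extend the given family componentwise by Theorem \ref{linear}. The extension generates a finite-dimensional module, which is completely reducible because $\fg$ is semisimple. Its projection onto the invariant vectors is a complete system with the same restriction.
\end{proof}

\subsection{The existence theorem}
Consider a Wightman theory \cite{SW} of finitely many fields with finitely many components and normal commutation relations. Let $P$ be its energy-momentum. For any $\mu>0$ we take
\[
\Sigma_Y=\Sigma:=\mathrm{sp}(P)\cup V_\mu\ .
\]
This is exactly $\mathrm{sp}(P)$ when the spectrum contains all masses above $\mu$. Assign a field $\Phi_i$ to each $i\in I$. Then
\begin{equation}\label{w}
w_{(i_1|\cdots|i_n)}:=\pm\langle\Omega,\Phi_{i_1}(x_{i_1})\cdots\Phi_{i_n}(x_{i_n})\Omega\rangle
\end{equation}
is an invariant local family, where $\pm$ is the sign of the permutation of the Fermi fields.

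Anti-time-ordered products are defined in $\fA$ by $\sum_{X\subseteq Y}(-1)^{|X|}\bar T(X)=S(Y)^{-1}$. The rule $T(X)^\dagger:=\bar T(X)$ extends to an antilinear involution of $\fA$ which reverses products. It fixes $T(X)$ when $X$ is a singleton, and it preserves each $\cJ_x$, as one sees by inverting \eqref{fact}.

\begin{theorem}[Sharp time-ordered functions]\label{main}
For every finite $I$ and every choice of the fields $\Phi_i$, there are tempered distributions $t_\omega$, one for each word, such that:
\begin{itemize}
\item[(i)] for words of singletons they are the Wightman functions \eqref{w};
\item[(ii)] causal factorization (F) and locality (L) hold;
\item[(iii)] $p_Y\in\Sigma$ on the spectrum of $t_\omega$, for every cut $Y$ of $\omega$;
\item[(iv)] they are Poincar\'e covariant;
\item[(v)] they are symmetric, up to the Fermi signs, under permutations of identical fields;
\item[(vi)] if the fields are hermitian Bose fields, then $\overline{t(\omega)}=t(\omega^\dagger)$.
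\end{itemize}
\end{theorem}
\begin{proof}
Proposition \ref{cov} gives (i)--(iv), since invariance under $\fg$ implies invariance under the connected group. The systems with these properties form an affine space. The permutations of identical fields act on it, and averaging over them gives (v).

For (vi), put $t^\dagger(\omega):=\overline{t(\omega^\dagger)}$. This satisfies (F), and hence (L), because $\dagger$ preserves the ideals $\cJ_x$. The element $\omega^\dagger$ is a combination of splittings of the reversed word, whose cuts are the complements of the cuts of $\omega$. Complex conjugation reverses momenta, and $p_{I\setminus Y}=-p_Y$. So $t^\dagger(\omega)$ is of type $\omega$. By hermiticity $t^\dagger$ satisfies (i), and it inherits (iv) and (v). Then $\frac12(t+t^\dagger)$ has all the properties.
\end{proof}

\subsection{Retarded functions and operators}

\begin{corollary}
Let $o\in I$ and $Z=I\setminus o$. The retarded and advanced functions $t(R_o)$ and $t(A_o)$ are tempered and Poincar\'e covariant. They are supported where all $x_i$ lie in $x_o-\bar V$ and in $x_o+\bar V$, respectively. Their Fourier transforms coincide on the open set where $p_Y\notin\Sigma\cup(-\Sigma)$ for all non-empty $Y\subseteq Z$.
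\end{corollary}
\begin{proof}
The supports follow from Lemmas \ref{germs} and \ref{bog}(i). Each word in $A_o-R_o$ begins or ends with a block $Y\subseteq Z$, so the last claim follows from Theorem \ref{main}(iii).
\end{proof}

\begin{corollary}\label{op}
Let $\Phi$ be a hermitian scalar Wightman field. There are a vector space $\tilde D$ with a non-degenerate hermitian form, an isometric representation of the Poincar\'e group with an invariant vector $\tilde\Omega$, and covariant symmetric operator valued distributions $T_n$, $n\ge1$, with the following properties. The $T_n$ leave $\tilde D$ invariant and factorize causally, and the adjoint of $T_n(f)$ is $\bar T_n(\bar f)$. The form is positive semidefinite on the subspace generated from $\tilde\Omega$ by $T_1$. Modulo null vectors, this subspace is the Wightman domain of $\Phi$, and $T_1$ acts on it as $\Phi$.
\end{corollary}
\begin{proof}
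Take the direct sum, over all finite sequences $(n_1,\dots,n_k)$, of the spaces of Schwartz functions of $n_1+\dots+n_k$ points which are symmetric within each group. It is a unital algebra under the tensor product, and $\dagger$ induces an involution on it. By Theorem \ref{main}(v),(vi), the distributions $t_\omega$ define a hermitian invariant functional $\tau$ on this algebra.

Let $\tilde D$ be the quotient by the radical of the form $\tau(B^\dagger C)$, which is a left ideal. Let $T_n(f)$ act by left multiplication. Since (F) holds in every position of every word, causal factorization holds in all matrix elements, and so as an operator identity. The last statements follow from Theorem \ref{main}(i) and the Wightman reconstruction theorem.
\end{proof}

\section{Concluding remarks}
We have shown that a complete system of sharp, covariant time-ordered functions need not be postulated: it exists in every Wightman theory. Its freedom at each diagonal is described by \eqref{contact}. Consequently, any statement deduced from the linear properties of such a system alone holds under the Wightman axioms.

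The construction for $n$ points uses only the $n$-point functions, and never positivity. So it applies to truncated functions, and to theories with indefinite metric which satisfy the spectrum condition. It also applies to the scalar four-point functions which \cite{KQR} derive from the Euclidean axioms of conformal field theory, where it gives Poincar\'e covariant time-ordered correlators. The dimension of space-time enters only through the semisimplicity of $\fg$, so the proofs hold in any dimension $d\ge3$.

Two questions are not answered here. First, the form on $\tilde D$ in Corollary \ref{op} may be indefinite. We have not proved that the $T_n$ can be realized as operators on the physical Hilbert space, which would require the counterterms to be correlation functions of local fields acting on that space. Second, we have imposed no Ward identities or field equations on the time-ordered functions. Whether these can be satisfied within the freedom \eqref{contact} is the problem of anomalies, which can now be posed for the correlation functions of any Wightman theory.

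\end{document}
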